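# The subadditive pressure of matrix products is piecewise analytic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Falconer's subadditive pressure is piecewise real analytic, with finitely many pieces, for every finite tuple of invertible matrices. This answers a question of Fraser. We also prove that the norm pressure of every irreducible tuple is analytic, and that the conditional block entropies of every finite hidden Markov model converge exponentially fast. The common tool is the likelihood-ratio argument that Chen and Kiefer used to study the total variation distance of labelled Markov chains.

## 1. Introduction

Let $A_1,\dots,A_N$ be real $d\times d$ matrices, and write $A_w=A_{a_1}\cdots A_{a_n}$ for a word $w=a_1\cdots a_n$. For an integer $0\le m<d$ and $s\in[m,m+1]$, the singular value function is
$$\varphi^s(A)=\|\wedge^mA\|^{m+1-s}\,\|\wedge^{m+1}A\|^{s-m}.\tag{1}$$
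For $s\ge d$ put $\varphi^s(A)=|\det A|^{s/d}$. Falconer's *subadditive pressure* [Fa] is
$$P_F(s)=\lim_n\frac1n\log\sum_{|w|=n}\varphi^s(A_w).$$
For contractions, its zero is the affinity dimension, the basic quantity in the dimension theory of self-affine sets.

This pressure can have phase transitions at non-integer $s$. Fraser [Fr, Question 5.1] asked, for invertible matrices:

> Is the pressure always piecewise real analytic or at least piecewise differentiable?

Here "piecewise" means with finitely many pieces.

### Previous results

To my knowledge, the best previous results are as follows.

- Fraser [Fr] gave a positive answer for simultaneously triangularisable contractions. Dominated tuples are covered by the classical additive formalism.
- On $[0,1]$, $P_F$ is the *norm pressure*, the growth rate of $\sum_w\|A_w\|^s$. Guivarc'h and Le Page [GL] proved that the norm pressure is analytic for $s>0$ when the tuple is invertible, strongly irreducible and *proximal*, meaning that some limit of normalised products has rank one. Hautecœur [Ha] weakened these hypotheses to irreducibility and proximality.
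- Without proximality, the norm pressure was known to be differentiable for irreducible tuples (see [FK]) and for nonnegative tuples with irreducible sum [FL].
- For arbitrary invertible tuples, Bochi and Morris [BM] proved that each $s$ has finitely many ergodic equilibrium states. This does not bound the number of phase transitions.

### New results

**Theorem 1.** *Let $A_1,\dots,A_N\in GL_d(\mathbb R)$. On each interval $[m,m+1]$ with $0\le m<d$, the function $P_F$ is the maximum of finitely many functions that are real analytic on a neighbourhood of that interval. In particular, $P_F$ is piecewise real analytic on $[0,\infty)$, with finitely many pieces.*

More generally, take $k$ tuples of real square matrices $(A_{j,a})_{a=1}^N$, $1\le j\le k$, and put
$$P(t)=\lim_n\frac1n\log\sum_{|w|=n}\ \prod_{j=1}^k\|A_{j,w}\|^{t_j}.$$
Call a function on $[0,\infty)^k$ *analytic* if it is locally the restriction of a real analytic function on an open subset of $\mathbb R^k$.

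**Theorem 2.** *(a) For arbitrary matrices, $P$ is either identically $-\infty$ on $(0,\infty)^k$, or the maximum of finitely many analytic functions there.*

*(b) For invertible matrices, $P$ is the maximum of finitely many analytic functions on $[0,\infty)^k$.*

**Corollary 3.** *Suppose a nonzero tuple is irreducible, or consists of nonnegative matrices with irreducible sum. Then its norm pressure is real analytic on $(0,\infty)$.*

Consider a self-similar measure generated by maps $x\mapsto\rho x+b_i$ on $\mathbb R$ satisfying the finite type condition. Feng [Fe1] showed that its $L^q$-spectrum for $q>0$ is $P(q)/\log\rho$, where $P$ is the norm pressure of a nonnegative tuple with irreducible sum. He deduced differentiability. By Corollary 3, **these spectra are real analytic on $(0,\infty)$**. This includes every Bernoulli convolution for which $1/\rho$ is a Pisot number.

The main lemma also settles a problem in information theory. Birch [Bi] proved that conditional block entropies converge exponentially for hidden Markov models with positive transition probabilities. Travers [Tr] extended this to path-mergeable models and noted that no general bound was known.

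**Theorem 4.** *Let $(Y_n)$ be any stationary hidden Markov process with finitely many states and outputs, and let $h$ be its entropy rate. There are $C<\infty$ and $\theta<1$ such that*
$$0\le H(Y_{n+1}\mid Y_1^n)-h\le I(Y_{-\infty}^0;Y_{n+1}^\infty\mid Y_1^n)\le C\theta^n .$$

### Method and credits

Chen and Kiefer [CK] compare two initial distributions of a labelled Markov chain through their likelihood ratio. This ratio is a martingale, so it converges. When the limit is positive, finite dimensionality forces the two conditional state distributions to become asymptotically *language equivalent*, although they need not approach each other. This is a finite-dimensional form of merging of opinions [BD].

We read their argument as a statement about matrices: **modulo language equivalence, proximality is automatic** (Section 2). Section 3 reduces the pressure to finitely many irreducible pieces. Sections 4 and 5 obtain a spectral gap for each piece, on functions that respect language equivalence. Section 6 treats zero exponents, which is needed to prevent phase transitions from accumulating at integers.

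Several other ideas are borrowed.

- The submultiplicative use of exterior squares follows [BFPP], and the transfer operator estimates follow [GL, Ha].
- The finite unions of subspaces in Section 3 are inspired by [BM] and by the linear hull of [BS].
- Tensor powers were used for rational exponents in [Mo].
- Section 6 adapts the arguments of Guivarc'h–Raugi and Le Page for independent matrices; see [BL].

### Conventions and quoted results

Linear maps act on the right, and $A^*$ denotes the adjoint. We have $\|\wedge^2A\|=\sigma_1(A)\sigma_2(A)$, the product of the two largest singular values. Graphs are finite directed multigraphs, and paths may be empty. Constants in $\lesssim$ and $\asymp$ are independent of paths, lengths and points.

Besides textbook facts, we use the following four results.

**(F)** [Fe2, Theorem 5.5]. Let $\Phi\ge0$ be a submultiplicative function on words over a finite alphabet, positive on some nonempty word. Suppose it is *quasi-multiplicative*: $\max_{\gamma\in F}\Phi(w\gamma w')\gtrsim\Phi(w)\Phi(w')$ for some finite set $F$ of words. Then the growth rate $\lambda=\lim_n(\sum_{|w|=n}\Phi(w))^{1/n}$ is positive, and there is an ergodic shift-invariant probability measure $\mu$ with $\mu[w]\asymp\lambda^{-|w|}\Phi(w)$.

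**(H)** [He]. Let $\mathcal L$ be a bounded operator on a Banach space whose unit ball is totally bounded for a weaker norm $|\cdot|$. If $\|\mathcal L^nf\|\le Cr^n\|f\|+C_n|f|$ for all $n$, then the essential spectral radius of $\mathcal L$ is at most $r$.

**(P)** [Ka, Chapter VII]. Let $\mathcal L_s$ be a holomorphic family of bounded operators, and let $\lambda$ be an isolated, algebraically simple eigenvalue of $\mathcal L_{s^0}$. For $s$ near $s^0$, a fixed small disc about $\lambda$ contains exactly one spectral value of $\mathcal L_s$, and this value is holomorphic in $s$.

**(K)** [Ke]. If the partial sums of a stationary integrable sequence tend to $-\infty$ almost surely, then its mean is negative.

## 2. Proximality modulo language equivalence

Attach to each vertex $v$ of a graph a nonzero Euclidean space $U_v$, a closed convex cone $C_v$ spanning it, and a linear functional $\chi$ that is positive on $C_v\setminus\{0\}$. Attach to each edge $e:u\to v$ a linear map $T_e:U_u\to U_v$ with $C_uT_e\subset C_v$. Assume that for some $\rho>0$,
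$$\sum_{e\text{ from }u}\chi(zT_e)=\rho\,\chi(z)\qquad(z\in U_u).\tag{2}$$
Two vectors are *language equivalent* if their difference lies in
$$\mathcal N_v=\{z:\chi(zT_w)=0\text{ for all paths }w\text{ from }v\}.$$
These subspaces are invariant. Let $B_w$ be the map induced by $T_w$ on the quotients $\bar U_v=U_v/\mathcal N_v$. The functional $\chi$ descends to the quotients, and we write $\bar z$ for the class of $z$.

**Lemma 5.** *There is $\theta<1$ such that $\sum_{|w|=n}\|\wedge^2B_w\|^{1/2}\lesssim(\theta\rho)^n$.*

*Proof.* Rescale so that $\rho=1$. Fix a vertex $u$ and an interior point $p$ of $C_u$ with $\chi(p)=1$. By (2), $\pi(w)=\chi(pT_w)$ defines a probability measure on infinite paths from $u$.

For $z\in U_u$ we have $Kp\pm z\in C_u$ for some $K\lesssim\|z\|$. Since $\chi$ is comparable to the norm on the cones, $\|T_w\|\lesssim\pi(w)$. We may therefore ignore paths with $\pi(w)=0$.

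Fix $z$. The likelihood ratio $L(w)=\chi(zT_w)/\pi(w)$, evaluated on the first $n$ edges, is a bounded martingale $L_n$. Put $r_w=(z-L(w)p)T_w$. Then
$$\chi(r_wT_\gamma)=\pi(w\gamma)\big(L(w\gamma)-L(w)\big),$$
and so
$$\sum_{|w|=n}\sum_{|\gamma|=l}|\chi(r_wT_\gamma)|=\mathbb E|L_{n+l}-L_n|.\tag{3}$$
The right side tends to zero as $n\to\infty$. Finitely many of the functionals $\chi(\,\cdot\,T_\gamma)$ cut out each $\mathcal N_v$, so $\sum_{|w|=n}\|\bar r_w\|\to0$.

Let $z$ run through a basis. It follows that $B_w$ lies within $\varepsilon_w$ of the rank-one map $\bar z\mapsto\pi(w)^{-1}\chi(\bar zB_w)\,\bar pB_w$, where $\sum_{|w|=n}\varepsilon_w\to0$. Thus $\sigma_2(B_w)\le\varepsilon_w$, while $\sigma_1(B_w)\lesssim\pi(w)$. Applying Cauchy–Schwarz and summing over $u$ gives
$$a_n:=\sum_{|w|=n}\|\wedge^2B_w\|^{1/2}\longrightarrow0.$$
Since $a_{n+l}\le a_na_l$, the convergence is exponential. ∎

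*Proof of Theorem 4.* Let $(X_n)$ be the hidden chain, and discard the states of stationary probability zero. Take one vertex, the nonnegative orthant as cone, and the sum of coordinates as $\chi$. Put
$$T_a(i,i')=\Pr(Y_1=a,\,X_1=i'\mid X_0=i).$$
In the proof above, let $p$ be the stationary distribution and $z=p_i\delta_i$. Then $L_n=\Pr(X_0=i\mid Y_1^n)$.

We have
$$\pi(w)\bar r_w=\chi(\bar pB_w)\,\bar zB_w-\chi(\bar zB_w)\,\bar pB_w,$$
which is a fixed linear function of $\bar pB_w\wedge\bar zB_w$. Hence
$$\|\bar r_w\|\lesssim\|\wedge^2B_w\|/\pi(w)\lesssim\|\wedge^2B_w\|^{1/2}.$$
The sum $\sum_{|\gamma|=l}|\chi(rT_\gamma)|$ is at most $\|r\|_1$ and depends only on $\bar r$. It is therefore $\lesssim\|\bar r\|$, uniformly in $l$. By (3) and Lemma 5, $\sup_l\mathbb E|L_{n+l}-L_n|\lesssim\theta^n$.

The function $-x\log x$ is $\frac12$-Hölder on $[0,1]$. Summing over $i$ gives, uniformly in $l$,
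$$I(X_0;Y_{n+1}^{n+l}\mid Y_1^n)=H(X_0\mid Y_1^n)-H(X_0\mid Y_1^{n+l})\lesssim\theta^{n/2}.$$
Given $X_0$, the past $Y_{-\infty}^0$ is independent of $Y_1^\infty$. So the same bound holds with $Y_{-\infty}^0$ in place of $X_0$, and we may let $l\to\infty$. Finally, $H(Y_{n+1}\mid Y_1^n)-h=I(Y_{-\infty}^0;Y_{n+1}\mid Y_1^n)$. ∎

## 3. Reduction to irreducible systems

A *system* consists of a graph, nonzero Euclidean spaces $V_{j,v}$ for $1\le j\le k$ at each vertex, and linear maps $A_{j,e}:V_{j,u}\to V_{j,v}$ on each edge $e:u\to v$. Write $A_w=(A_{j,w})_j$ and
$$\Phi_t(w)=\prod_j\|A_{j,w}\|^{t_j},\qquad Z_n=\sum_{|w|=n}\Phi_t(w),\qquad P(t)=\lim_n\tfrac1n\log Z_n.$$
Theorem 2 concerns systems with one vertex.

A path is *live* if all $A_{j,w}$ are nonzero. A system is *invertible* if all its maps are. The *transpose* of a system reverses the edges and takes adjoints; it has the same pressure.

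A system is **jointly irreducible** if, for all vertices $u,v$ and all nonzero $x_j\in V_{j,u}$, $y_j\in V_{j,v}$, some path $w:u\to v$ satisfies $\prod_j\langle x_jA_{j,w},y_j\rangle\ne0$.

A system is **strongly irreducible** if it is invertible, its graph is strongly connected, and for no $j$ is there a finite nonempty family of nonzero proper subspaces of the spaces $V_{j,v}$ that the edge maps carry into itself.

We use the following elementary implication, with the convention $Z_0'=Z_0''=1$:
$$Z_n\lesssim n^C\Big(Z'_n+Z''_n+\sum_{l<n}Z'_lZ''_{n-1-l}\Big)\quad\Longrightarrow\quad P\le\max(P',P'').\tag{4}$$

**Lemma 6.** *Fix $j$ and subspaces $W_v\subset V_{j,v}$ with $W_uA_{j,e}\subset W_v$ for all edges $e:u\to v$. Form two systems by replacing $V_{j,v}$ with $W_v$ and with $V_{j,v}/W_v$, deleting vertices where the new space is zero. Then $P=\max(P^{\rm sub},P^{\rm quo})$ on $(0,\infty)^k$. If all three systems are invertible and no vertex is deleted, this holds on $[0,\infty)^k$.*

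*Proof.* The inequality $\ge$ is clear. In block triangular form, the corner block of $A_{j,w}$ is a sum over decompositions $w=w'ew''$ of terms with norm $\lesssim\|A^{\rm quo}_{j,w'}\|\,\|A^{\rm sub}_{j,w''}\|$. Bound this sum by $|w|$ times its largest term. Use submultiplicativity at the same cut in the other factors, and apply (4). ∎

**Proposition 7.**

*(a) On $(0,\infty)^k$, the pressure of any system is the maximum of the pressures of finitely many jointly irreducible systems. (The empty maximum is $-\infty$.)*

*(b) On $[0,\infty)^k$, the pressure of an invertible system is the maximum of the pressures of finitely many strongly irreducible systems.*

*(c) A strongly irreducible system is jointly irreducible, and its transpose is strongly irreducible.*

*Proof.* (a) A *box* at a vertex $a$ is a product $\prod_jW_j$ of subspaces $W_j\subset V_{j,a}$. It is *live* if all $W_j\neq0$. A box contained in a finite union of boxes lies in one of them. So such a union has finitely many maximal boxes.

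Suppose joint irreducibility fails for $x$ at $u$ and $y$ at $v$. Define subsets of $\prod_jV_{j,a}$ by
$$\mathcal W_a=\Big\{z:\prod_j\langle z_jA_{j,w},y_j\rangle=0\text{ for all }w:a\to v\Big\},$$
$$\mathcal W'_a=\Big\{z':\prod_j\langle z_j,z'_j\rangle=0\text{ for all }z\in\mathcal W_a\Big\}.$$
Each equation defines a finite union of boxes. By Hilbert's basis theorem, finitely many equations suffice, so both sets are finite unions of boxes. The family $\mathcal W$ is invariant under the system, and $\mathcal W'$ under its transpose. Neither family is the whole space at every vertex: $y\notin\mathcal W_v$, and $x\in\mathcal W_u$ gives $x\notin\mathcal W'_u$.

*Two covers.* Build a system with vertices $(a,W)$, where $W$ is a live maximal box of $\mathcal W_a$. For each edge $e:a\to b$ such that $WA_e$ is live, choose one maximal box $W^+$ of $\mathcal W_b$ containing $WA_e$, and draw an edge $(a,W)\to(b,W^+)$. Keep the original spaces and maps. Each original path has boundedly many lifts. By induction along the path,
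$$\text{if }D\subset\mathcal W_a\text{ is a box and }DA_w\text{ is live, then }w\text{ lifts.}\tag{5}$$
Build a second cover in the same way from $\mathcal W'$ and the transpose.

Let $w$ be a live path that does not lift to the first cover. Write $w=w'ew''$, where $ew'':a\to b$ is the shortest nonempty suffix that does not lift. Then $w''$ is empty or lifts. By (5), each $z\in\mathcal W_a$ satisfies $z_jA_{j,ew''}=0$ for some $j$. Therefore the box $\prod_jV_{j,b}A_{j,ew''}^*$ lies in $\mathcal W'_a$. Its image under $A_{w'}^*$ is live, because $w$ is live. So the reversal of $w'$ lifts to the second cover. By (4), $P$ is the maximum of the pressures of the two covers.

*Induction.* In each cover, the boxes supply invariant subspaces in all $k$ factors. Applying Lemma 6 in each factor writes $P$ as the maximum of $2^{k+1}$ pressures.

Call $\sum_j\dim V_{j,a}$ the *size* of a vertex $a$, and consider a resulting system from the first cover. If $\mathcal W_a$ is the whole space, at most one vertex lies over $a$, and it has the same size. Otherwise every vertex over $a$ has strictly smaller size, because its box is proper and live. The latter case occurs for some $a$. The same statements hold for the second cover.

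Thus the list of the numbers of vertices of each size, read from the largest size downward, decreases lexicographically. This order is well founded, so (a) follows by induction.

(b) The pressure is the maximum over strongly connected components, since a path changes component boundedly often. So assume the graph is strongly connected. Then all vertices have the same size.

Suppose factor $j$ has a finite invariant family as in the definition. The edge maps are injective, so the family has equally many members at each vertex, and the edges act on it bijectively. The cover with vertices $(v,W)$, for $W$ in the family, has the same pressure. Lemma 6 splits it into two invertible systems whose vertices all have smaller size. Induct on the size.

(c) Since edges act bijectively on any finite invariant family, taking orthogonal complements proves the claim about the transpose.

Suppose joint irreducibility fails, and form $\mathcal W$ as above. It contains a live box, since $x\in\mathcal W_u$. Its live boxes of greatest total dimension form a finite invariant family. By strong irreducibility, every factor of these boxes is the whole space. Hence $\mathcal W_a$ is the whole space for some $a$, and then for all $a$. This contradicts $y\notin\mathcal W_v$. ∎

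Systems with no live edge have pressure $-\infty$ and can be discarded. Theorem 2 therefore follows from the next statement.

**Theorem 8.** *Consider a system with a live edge. Its pressure is analytic at $t^0$ in each of these cases:*

- *Case I: the system is jointly irreducible and $t^0\in(0,\infty)^k$.*
- *Case II: the system is strongly irreducible and $t^0\in[0,\infty)^k$.*

Sections 4–6 prove Theorem 8. Throughout, $t$ ranges over the open orthant in Case I and the closed orthant in Case II.

## 4. Contracting coordinates

Let $X_v$ be the product of the unit spheres of the spaces $V_{j,v}$, and let $X=\bigsqcup_vX_v$. For a path $w$ starting at the vertex of $x\in X$, put
$$\Phi_t(x,w)=\prod_j\|x_jA_{j,w}\|^{t_j},\qquad x\cdot w=\Big(\frac{x_jA_{j,w}}{\|x_jA_{j,w}\|}\Big)_j .$$
The point $x\cdot w$ is defined when all the denominators are nonzero.

By joint irreducibility and compactness, there are $\delta>0$ and a finite set $F$ of paths such that any $x,y\in X$ admit $\gamma\in F$ with $|\langle x_jA_{j,\gamma},y_j\rangle|\ge\delta$ for all $j$. Take $y_j$ to be a most expanded unit vector of $A_{j,w}$. Then for every $x$ and $w$ there is $\gamma\in F$ with
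$$\|x_jA_{j,\gamma w}\|\ge\delta\|A_{j,w}\|\quad\text{for all }j.\tag{6}$$
It follows that $\Phi_t$, extended by zero to edge words that are not paths, is quasi-multiplicative. Let $\lambda=e^{P(t)}$, and let $\mu$ be the measure given by (F). Then $Z_n\asymp\lambda^n$. If $l$ bounds the lengths in $F$, then (6) gives
$$\sum_{|w|=n}\Phi_t(x,w)\ \lesssim\ \lambda^n\ \lesssim\sum_{n\le|w|\le n+l}\Phi_t(x,w).\tag{7}$$
The function $P$ is continuous: it is finite and convex in Case I, and Lipschitz in Case II.

We need a standard rigidity property of Gibbs measures.

**Lemma 9.** *Let $\Phi$ be as in (F), and let $0\le\Psi\lesssim\Phi$ be submultiplicative with the same growth rate $\lambda$. Then $\Psi\asymp\Phi$.*

*Proof.* Fekete's lemma and (F) give $\lambda^n\le\sum_{|w|=n}\Psi(w)\lesssim\lambda^n$. Let $\nu_n$ be the probability on words of length $n$ proportional to $\Psi$. Then $\nu_n(w)\lesssim\mu[w]$.

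Fix a word $\gamma$. By ergodicity its frequency tends to $\mu[\gamma]$ in $\mu$-probability, and hence in $\nu_n$-probability. By submultiplicativity, the $\nu_n$-probability that $\gamma$ occurs at a given position is $\lesssim\lambda^{-|\gamma|}\Psi(\gamma)$. Thus $\mu[\gamma]\lesssim\lambda^{-|\gamma|}\Psi(\gamma)$, with a constant independent of $\gamma$. ∎

### Applying Lemma 5

Choose a basis $m^1,\dots,m^k$ of $\mathbb R^k$ with even integer entries. Write $t(s)=\sum_is_im^i$ and $t^0=t(s^0)$. With $\mathbf e_i$ the standard basis, the choice is as follows.

- In Case I, take $m^i=(2,\dots,2)+2K\mathbf e_i$, with the integer $K$ so large that all $s_i^0>0$.
- In Case II, take $m^i=2\mathbf e_i$.

Fix $i$, and put $\hat x=\bigotimes_jx_j^{\otimes m^i_j}$. Let $U_v$ be the span of $\{\hat x:x\in X_v\}$, and let $C_v$ be the convex cone that this set generates. Since the exponents are even, $\prod_j\|x_j\|^{m^i_j}$ is a linear function of $\hat x$. It equals $1$ on the compact generating set, so $C_v$ is closed. The maps $T_e=\bigotimes_jA_{j,e}^{\otimes m_j^i}$ preserve these cones.

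Each $\Phi_{m^i}(x,w)$ is also a linear function of $\hat x$. Put $\rho_i=e^{P(m^i)}$. By (7), the Cesàro means of $\rho_i^{-n}\sum_{|w|=n}\Phi_{m^i}(x,w)$ have a limit point. This is a linear functional $\chi_i$ with $\chi_i(\hat x)\asymp1$ that satisfies (2) with $\rho=\rho_i$.

So Lemma 5 applies. Denote the quotient maps by $B_{i,w}$. Let $\zeta_i(x)$ be the class of $\hat x/\chi_i(\hat x)$, and set
$$q_i(x,w)=\chi_i(\zeta_i(x)B_{i,w}),\qquad M_i(w)=\max_xq_i(x,w).$$
Then
$$q_i(x,w)\asymp\Phi_{m^i}(x,w),\qquad M_i(w)\asymp\|B_{i,w}\|\asymp\Phi_{m^i}(w).$$
In both cases, $q_i(x,w)>0$ exactly when $x\cdot w$ is defined. When it is,
$$\zeta_i(x\cdot w)=\frac{\zeta_i(x)B_{i,w}}{q_i(x,w)},\qquad q_i(x,ww')=q_i(x,w)\,q_i(x\cdot w,w').$$
In particular, $M_i$ is submultiplicative.

For live $w$ put $\kappa_i(w)=\|\wedge^2B_{i,w}\|/M_i(w)^2\lesssim1$. By (2), $\sum_{|w|=n}M_i(w)\ge\rho_i^n$. Lemma 5 therefore gives
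$$\inf_{w\text{ live}}\kappa_i(w)=0.\tag{8}$$

For $x,y$ at the same vertex, define the pseudometrics $d_i(x,y)=\|\zeta_i(x)-\zeta_i(y)\|$ and $d=\sum_id_i$. The vectors $\zeta_i(x)$ form a bounded subset of the hyperplane $\chi_i=1$, so $d_i(x,y)\asymp\|\zeta_i(x)\wedge\zeta_i(y)\|$. Consequently
$$d_i(x\cdot w,y\cdot w)\asymp\frac{\|\zeta_i(x)B_{i,w}\wedge\zeta_i(y)B_{i,w}\|}{q_i(x,w)\,q_i(y,w)}\lesssim\frac{\|\wedge^2B_{i,w}\|\,d_i(x,y)}{q_i(x,w)\,q_i(y,w)}.\tag{9}$$

**Lemma 10.** *Let $s\in[0,\infty)^k$, $t=t(s)$ and $0<2\alpha<s_i$. Then for some $\theta<1$,*
$$\sum_{|w|=n,\ w\text{ live}}\Phi_t(w)\,\kappa_i(w)^\alpha\lesssim(\theta e^{P(t)})^n.$$
*Moreover, there are live paths with $\max_i\kappa_i(w)$ arbitrarily small.*

*Proof.* The summand is comparable to the submultiplicative function
$$\Psi_i(w)=\|\wedge^2B_{i,w}\|^\alpha\,M_i(w)^{s_i-2\alpha}\prod_{i'\ne i}M_{i'}(w)^{s_{i'}}.$$
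We have $\Psi_i\lesssim\Phi_t$, but by (8) the two are not comparable. By Lemma 9, $\Psi_i$ has strictly smaller growth rate.

For the last claim take $s=(1,\dots,1)$, sum the estimate over $i$, and compare with $Z_n\asymp e^{nP(t)}$. ∎

## 5. The transfer operator

Put $g_s(x,w)=\prod_iq_i(x,w)^{s_i}$, and define
$$\mathcal L_sf(x)=\sum_eg_s(x,e)\,f(x\cdot e),$$
omitting terms in which $x\cdot e$ is undefined. For $s$ near $s^0$ this operator acts on $C(X)$, because the weight tends to zero wherever a term becomes undefined. Its $n$th power is the corresponding sum over paths of length $n$. For real $s\geq0$ near $s^0$, we have $g_s(x,w)\asymp\Phi_{t(s)}(x,w)$.

For such $s$, apply the Schauder–Tychonoff theorem to the normalisation of $\nu\mapsto\mathcal L_s^*\nu+\nu$. This gives a probability eigenmeasure $\nu_s$ of $\mathcal L_s^*$. Integrating (7) identifies the eigenvalue:
$$\mathcal L_s^*\nu_s=e^{P(t(s))}\nu_s.\tag{10}$$

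From now on $g,\mathcal L,\Phi,\lambda,\mu$ refer to $s^0$ and $t^0$. Take $\alpha\in(0,1)$ with $2\alpha<s_i^0$ whenever $s_i^0>0$. Let $[f]$ be the least constant such that $|f(x)-f(y)|\le[f]\,d(x,y)^\alpha$ for all $x,y$ at the same vertex. Let $\mathcal H$ be the Banach space of complex functions on $X$ with finite norm $\|f\|_\infty+[f]$. Its unit ball is compact in $C(X)$.

Put
$$g^-(x,y,w)=\prod_i\min\{q_i(x,w),q_i(y,w)\}^{s_i^0}.$$
Since $|q_i(x,w)-q_i(y,w)|\lesssim M_i(w)\,d(x,y)$, we have
$$0\le g(x,w)-g^-(x,y,w)\lesssim\Phi(w)\,d(x,y)^\alpha.\tag{11}$$
By (7) and (11), the functions $\lambda^{-n}\mathcal L^n1$ are bounded in $\mathcal H$, and their Cesàro means are bounded away from zero. A uniform limit point of these means is a function
$$h\in\mathcal H,\qquad h>0,\qquad\mathcal Lh=\lambda h.$$

**Proposition 11.** *For every sufficiently small $\alpha>0$ there is $\theta<1$ such that, for each $i$,*
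$$\sum_{|w|=n}g^-(x,y,w)\,d_i(x\cdot w,y\cdot w)^\alpha\lesssim(\theta\lambda)^n\,d_i(x,y)^\alpha .$$
*Terms with $g^-=0$ are omitted.*

If $s_i^0>0$, then (9) bounds the summand by a constant times $\Psi_i(w)\,d_i(x,y)^\alpha$, and Lemma 10 applies. The possibility $s_i^0=0$ arises only in Case II and is treated in Section 6.

*Proof of Theorem 8, given Proposition 11.*

**The eigenvalue $\lambda$ is isolated.** In $\mathcal L^nf(x)-\mathcal L^nf(y)$, write both weights as $g^-+(g-g^-)$. Proposition 11, (11) and (7) give
$$[\mathcal L^nf]\lesssim(\theta\lambda)^n[f]+\lambda^n\|f\|_\infty,\qquad\|\mathcal L^nf\|_\infty\lesssim\lambda^n\|f\|_\infty .$$
By (H), $\lambda$ is an isolated eigenvalue of finite multiplicity on $\mathcal H$.

**It is simple.** Let $f\in\mathcal H$ be real with $\mathcal Lf=\lambda f$. For each $n$, the value $(f/h)(x)$ is an average, with positive weights, of the values $(f/h)(x\cdot w)$ over all $w$ of length $n$ for which $x\cdot w$ is defined. So the sets where $f/h$ is maximal and minimal are both invariant.

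Take $x$ in the first set and $y$ in the second. Given a live path $w$, (6) provides $\gamma,\gamma'\in F$ with
$$q_i(x\cdot\gamma,w)\asymp M_i(w)\asymp q_i(y\cdot\gamma',w)\quad\text{for all }i.$$
By (9), $d(x\cdot\gamma w,\,y\cdot\gamma'w)\lesssim\max_i\kappa_i(w)$. By Lemma 10 this can be made arbitrarily small. Since $f/h\in\mathcal H$, its maximum equals its minimum.

The eigenspace is therefore spanned by $h$. The equation $(\mathcal L-\lambda)f=h$ has no solution, as integration against $\nu_{s^0}$ shows. So $\lambda$ is algebraically simple.

**The family $\mathcal L_s$ is holomorphic.** We first check that it is uniformly bounded on $\mathcal H$ for complex $s$ near $s^0$.

- In Case II, the functions $q_i(\cdot,e)$ are positive and $d$-Lipschitz, and the maps $x\mapsto x\cdot e$ are $d$-Lipschitz by (9).
- In Case I, we have $\operatorname{Re}s_i>2\alpha$. The estimates above apply with $n=1$, using $|a^z-b^z|\le\frac{|z|}{\operatorname{Re}z}\,|a^{\operatorname{Re}z}-b^{\operatorname{Re}z}|$ for $a,b\ge0$.

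Each value $\mathcal L_sf(x)$ is holomorphic in $s$. Cauchy's formula, applied pointwise, bounds the Taylor coefficients in operator norm. Thus $s\mapsto\mathcal L_s$ is holomorphic.

**Conclusion.** By (P), the operator $\mathcal L_s$ has exactly one spectral value $\lambda(s)$ near $\lambda$, and it is holomorphic in $s$. For real $s\geq0$ near $s^0$, (10) shows that $e^{P(t(s))}$ is a spectral value, because $\nu_s$ is a nonzero continuous functional on $\mathcal H$. This value is near $\lambda$ by continuity of $P$. Hence $P(t(s))=\log|\lambda(s)|$, which is analytic. Since $s\mapsto t(s)$ is a linear isomorphism, the theorem follows. ∎

## 6. Zero exponents

We complete the proof of Proposition 11. Throughout this section we are in Case II. Put
$$p(x,w)=\lambda^{-|w|}\,g(x,w)\,\frac{h(x\cdot w)}{h(x)}.$$
These are the path probabilities of a Markov chain on the compact space $X$. They are continuous and strictly positive, and
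$$p(x,w)\lesssim\mu[w].\tag{12}$$
Call a measure on $X$ *proper* if it gives zero mass to $\{x\in X_v:x_j\in W\}$ for all $j,v$ and all proper subspaces $W\subset V_{j,v}$.

**Lemma 12.** *Every ergodic stationary measure $\eta$ of this chain is proper.*

*Proof.* Suppose properness fails in factor $j$. Among the subspaces of the spaces $V_{j,v}$ that have positive mass, take those of least dimension. They form an invariant family, since $p>0$. We show that this family is finite, which contradicts strong irreducibility.

Fix a member $W_0$, of mass $a>0$. For any member $W$, run the stationary chain conditioned on its $j$th coordinate starting in $W$. By ergodicity, the probability that this coordinate lies in $W_0$ at time $n$ has Cesàro limit $a$.

By minimality, $W\cap W_0A_{j,w}^{-1}$ has zero mass unless $WA_{j,w}=W_0$. So by (12), the same probability is at most
$$C\sum_{|w|=n}\mu[w]\,\mathbf 1\{WA_{j,w}=W_0\},$$
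with $C$ independent of $W$. For each $w$, at most one $W$ satisfies this equality. Summing over finitely many members and taking Cesàro limits shows that the family has at most $C/a$ members. ∎

Put $\tilde h(x)=h(x)\prod_i\chi_i(x_i\otimes x_i)^{s_i^0}$. Then $p(x,e)=\lambda^{-1}\Phi(x,e)\,\tilde h(x\cdot e)/\tilde h(x)$. So the proper measure $\nu=\eta/\tilde h$ satisfies
$$\int f\,d\nu=\lambda^{-1}\int\sum_e\Phi(x,e)\,f(x\cdot e)\,d\nu(x).$$
It charges every $X_v$, by strong connectivity. From now on, $\nu$ denotes the measure obtained in this way for the **transposed** system. This is permitted by Proposition 7(c).

Let $R=(R_j)$ be a tuple of nonzero maps $R_j:V_{j,u}\to V_{j,v}$. Define a measure $\nu[R]$ on $X_u$ as the image of
$$\prod_j\|y_jR_j^*\|^{t_j^0}\,d\nu|_{X_v}(y)\qquad\text{under}\qquad y\mapsto\big(y_jR_j^*/\|y_jR_j^*\|\big)_j.$$
Properness has three consequences:

- the measure $\nu[R]$ is well defined and nonzero;
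- it is weakly continuous in $R$, by dominated convergence;
- the support of its $j$th marginal spans exactly $(\ker R_j)^\perp$.

Let $\bar\nu[R]$ be its normalisation, which is unchanged by positive rescaling of the $R_j$. The eigenmeasure equation gives
$$\nu[A_w]=\lambda^{-1}\sum_e\nu[A_{we}].\tag{13}$$

**Lemma 13.** *Fix $j$, and write $w_n$ for the prefixes of an infinite path $\omega$.*

*(a) For each nonzero $z\in V_{j,u}$ and $\mu$-almost every $\omega$ from $u$, we have $\inf_n\|zA_{j,w_n}\|/\|A_{j,w_n}\|>0$.*

*(b) For $\mu$-almost every $\omega$, we have $\kappa_j(w_n)\to0$.*

*Proof.* By (13), $\bar\mu[w]=\lambda^{-|w|}\nu[A_w](X)$ defines a finite measure on infinite paths. The function $R\mapsto\nu[R](X)$ is continuous and positive on the compact set of tuples of norm-one maps. Hence $\bar\mu\asymp\mu$.

Under $\bar\mu$, the measures $\bar\nu[A_{w_n}]$ form a martingale. They converge weakly almost surely to a probability measure $\nu_\omega$, and
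$$\int_{\omega\text{ from }u}\nu_\omega\,d\bar\mu(\omega)=\nu|_{X_u}.\tag{14}$$

Fix a path $\gamma$ and $f\in C(X)$. Orthogonality of martingale increments gives
$$\sum_{w:\ w\gamma\text{ is a path}}\bar\mu[w\gamma]\,\big|\bar\nu[A_{w\gamma}](f)-\bar\nu[A_w](f)\big|^2<\infty.$$
By invertibility, $\bar\mu[w\gamma]\ge c_\gamma\,\bar\mu[w]$ for some $c_\gamma>0$. Let $f$ run through a countable dense set. We conclude that almost surely, for every $\gamma$,
$$\bar\nu[A_{w_n\gamma}]\to\nu_\omega\quad\text{along those }n\text{ for which }w_n\gamma\text{ is a path.}\tag{15}$$

A *limit tuple* from $u$ to $v$ is an element of the closure of $\{(A_{i,w}/\|A_{i,w}\|)_i: w:u\to v\}$. By joint irreducibility, any two limit tuples $R,R'$ can be *linked*: for some path $\gamma$, all components of $RA_\gamma R'$ are nonzero. After normalisation, this product is again a limit tuple. Let $r$ be the least rank of the $j$th component of any limit tuple, attained by $R^0$.

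Take $\omega$ satisfying (15), and let $R$ be any limit point of its normalised prefixes. By continuity, $\bar\nu[RA_\gamma]=\nu_\omega$ for every path $\gamma$ from the end vertex of $R$, including the empty path. Now choose $\gamma$ linking $R$ to $R^0$. Approximating $R^0$ by paths gives
$$\bar\nu[R]=\nu_\omega=\bar\nu[RA_\gamma R^0].$$
Comparing the spans of the $j$th marginals shows that $\operatorname{rank}R_j\le r$. Hence $\operatorname{rank}R_j=r$.

(a) If the infimum is zero, then some limit point $R$ has $zR_j=0$. So $\nu_\omega$ is carried by $\{y:y_j\perp z\}$. By (14) and properness, this has probability zero.

(b) In Case II, $B_{j,w}$ is induced by $\operatorname{Sym}^2A_{j,w}$. By continuity, each limit tuple $R$ likewise induces a map $B(R)$ on the quotients. Its range is the image of $\operatorname{Sym}^2(\operatorname{range}R_j)$ in the quotient. By (8), some limit tuple $R^1$ has $\operatorname{rank}B(R^1)\le1$.

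Let $R$ be a limit point along $\omega$, and link $R^1$ to $R$ by a path $\gamma$. The $j$th component of $R^1A_\gamma R$ has rank at least $r$, and its range lies in that of $R_j$. The two ranges are therefore equal. So $B(R)$ has the same range as $B(R^1)B_{j,\gamma}B(R)$, and has rank at most one. This holds for every limit point, so $\kappa_j(w_n)\to0$. ∎

*Proof of Proposition 11 when $s_i^0=0$.* The maps $T_e$ are invertible and carry $\mathcal N_u$ into $\mathcal N_v$. By strong connectivity, these subspaces have equal dimensions, so the maps $B_{i,e}$ are invertible. If the quotients are one-dimensional, then $d_i=0$ and there is nothing to prove.

Otherwise, extend the chain to triples $(x,y,\xi)$, where $x,y\in X_v$ and $\xi$ is a unit vector in $\wedge^2\bar U_v$. Choose the edge $e$ with probability $p(x,e)$, and move all three coordinates by $e$, normalising $\xi$. This is a Feller chain on a compact space. The quantity
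$$S_n=\log\frac{\|\xi\,(\wedge^2B_{i,w_n})\|}{q_i(x,w_n)\,q_i(y,w_n)}$$
is an additive functional with bounded continuous increments. Moreover,
$$e^{S_n}\le\kappa_i(w_n)\,\frac{M_i(w_n)^2}{q_i(x,w_n)\,q_i(y,w_n)}.$$
By Lemma 13 and (12), $S_n\to-\infty$ almost surely from every starting point. By (K), $S_1$ has negative mean under every stationary measure.

It follows that $\max\mathbb ES_{n_0}<0$ for some $n_0$, where the maximum is over starting points. Indeed, otherwise choose for each $n$ a starting point with $\mathbb ES_n\ge0$, and average the laws of the first $n$ positions. A weak limit point of these averages would be a stationary measure under which $S_1$ has nonnegative mean.

Since $S_{n_0}$ is bounded, $\max\mathbb Ee^{\alpha S_{n_0}}<1$ for all small $\alpha>0$. The Markov property then gives $\max\mathbb Ee^{\alpha S_n}\lesssim\theta^n$ for some $\theta<1$.

If $d_i(x,y)=0$, the required estimate is trivial by (9). Otherwise take $\xi$ proportional to $\zeta_i(x)\wedge\zeta_i(y)$. By (9),
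$$d_i(x\cdot w_n,y\cdot w_n)\lesssim e^{S_n}d_i(x,y).$$
Since $g^-(x,y,w)\le g(x,w)\lesssim\lambda^{|w|}p(x,w)$, the proposition follows. ∎

This completes the proof of Theorem 8, and hence of Theorem 2.

## 7. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* Apply Theorem 2(b) to the tuples $(\wedge^mA_a)_a$ and $(\wedge^{m+1}A_a)_a$. Restrict to the closed segment $t=(m+1-s,\,s-m)$, $s\in[m,m+1]$. By (1), $P_F$ is the maximum of finitely many functions that extend analytically to a neighbourhood of $[m,m+1]$.

Any two of these functions either coincide on this compact interval or agree at only finitely many of its points. So $P_F$ has finitely many analytic pieces there. For $s\ge d$, we have $P_F(s)=\log\sum_a|\det A_a|^{s/d}$, which is analytic. ∎

*Proof of Corollary 3.* A nonzero irreducible tuple is a jointly irreducible system with one vertex, a live edge and $k=1$. So Theorem 8 applies.

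For a nonnegative tuple with irreducible sum, the function $\Phi(w)=\|A_w\|$ is quasi-multiplicative. Indeed, a largest entry of $A_w$ can be joined to a largest entry of $A_{w'}$ through a positive entry of a product of bounded length.

Put the tuple in block triangular form with irreducible diagonal blocks. By Lemma 6, some block $(A'_a)$ has the same pressure at $t=1$. This pressure is finite by (F), so the block is nonzero. Lemma 9 gives $\|A'_w\|\asymp\|A_w\|$. The two norm pressures therefore agree for all $t>0$, and the first case applies. ∎
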